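\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bS}{\mathbb S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fe}{\mathfrak e}
\newcommand{\rs}{r_\perp}
\newcommand{\rp}{r_\parallel}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
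\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Non-uniqueness for compressible Navier--Stokes]{Non-uniqueness for the compressible Navier--Stokes equations with continuous density and prescribed energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the unforced barotropic compressible Navier--Stokes equations with Newtonian viscosity on $\T^d$. For $d\ge3$ and any $C^1$ pressure law, every smooth datum without vacuum generates infinitely many weak solutions with continuous positive density and with velocity in $C_tL^2_x$. This is the compressible counterpart of the Buckmaster--Vicol theorem. The total energy can be prescribed, and every solution of the compressible Euler equations in the same class is a strong vanishing viscosity limit of such solutions. For $d=2$ and monotone pressure laws we prove non-uniqueness from every smooth datum without vacuum, with bounded density and time-integrable energy. The proof uses temporally intermittent building blocks with a position-dependent delay, which travel as compression pulses along channels of controlled density.
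\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction and main results}

\subsection{Introduction}

The subject of this paper is the barotropic compressible Navier--Stokes system (CNS) on $\T^d=\R^d/\Z^d$, $d\ge2$,
\begin{equation}\label{CNS}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\cF(\rho,u):=\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P(\rho)-\dv\bS(u)=0 .
\end{aligned}\right.
\end{equation}
Here $\rho$ is the density, $u$ is the velocity, and $\bS(u)=\mu(\nabla u+\nabla u^\top)+\nu(\dv u)\Id$. We assume throughout that
\begin{equation}\label{hyp}
\mu>0,\quad 2\mu+d\nu\ge0,\quad P\in C^1((0,\infty)),\quad\text{and, if } d=2,\quad P\ge0,\ P'\ge0 .
\end{equation}
This includes all polytropic and isothermal gases. The total energy is
\[
\cE[\rho,u](t)=\int_{\T^d}\Big(\frac12\rho|u|^2+\Pi(\rho)\Big)dx,\qquad \Pi(\rho)=\rho\int_1^\rho\frac{P(s)}{s^2}\,ds .
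\]

Local classical solutions go back to Nash \cite{N62}, and global ones near equilibrium to Matsumura--Nishida \cite{MN80}. Global weak solutions satisfying the energy inequality were obtained by Lions \cite{L98} and Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP01}. They obey a weak-strong uniqueness principle \cite{FJN12}.

Convex integration was brought into fluid dynamics by De Lellis--Sz\'ekelyhidi \cite{DS09,DS10}. For the compressible Euler equations it has produced many non-uniqueness results; see \cite{DS10,CDK15,MQ26}. For the 3D incompressible Navier--Stokes equations, Buckmaster--Vicol \cite{BV19} proved that weak solutions in $C_tL^2_x$ are not unique, that their energy can be prescribed, and that they approximate H\"older continuous Euler flows as the viscosity vanishes; see also \cite{BCV22}. Cheskidov--Luo \cite{CL22} then used intermittency in time to reach sharp results. Li--Zeng--Zhang \cite{LZZ22} treated the magnetohydrodynamic equations, whose geometry limits the spatial concentration of the building blocks. They showed that the missing concentration can be supplied in the time variable. This idea is our starting point.

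Viscous compressible flows are harder, because gradient errors cannot be put into the pressure. Li--Qu--Zeng--Zhang \cite{LQZZ22} proved non-uniqueness when the Laplacian is weakened to $(-\Delta)^\alpha$, $\alpha<1$. Related models are studied in \cite{LQZZ26,Li26}, and the one-dimensional system in \cite{1D26}. The work closest to ours is that of Huang--Zhou \cite{HZ26}. They prove non-uniqueness for \eqref{CNS} from the homogeneous rest state when $d\ge3$. In their construction the stress errors are small in the space-time integral, the datum for the density and momentum is attained in $C^1_x\times H^{-1}_x$, and each shear is concentrated in a third spatial direction.

\subsection{Main results}

We address two questions which, to our knowledge, these works leave open.
\begin{enumerate}
\item[$\bullet$] Does the Buckmaster--Vicol theorem hold for the 3D CNS? That is, can uniqueness fail from smooth data with $u\in C_tL^2_x$ and with a density that is bounded and bounded away from vacuum?
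\item[$\bullet$] Can uniqueness fail from smooth data, with bounded density, in dimension two?
\end{enumerate}
The answer to both is yes. We fix an arbitrary $T>0$.

\begin{definition}[Weak solutions]
A pair $(\rho,u)\in C([0,T];L^1_x)$ is a weak solution to \eqref{CNS} if $\rho$ is bounded, $\rho(t)>0$ a.e.\ for every $t$, the functions $\nabla u$, $\rho|u|^2$, $P(\rho)$ belong to $L^1_{t,x}$, and \eqref{CNS} holds in distributions on $(0,T)\times\T^d$. Its initial datum is $(\rho,u)(0)$.
\end{definition}

The next notion is the viscous analogue of the one in \cite{DS10}.

\begin{definition}[Subsolutions]
A triple $(\rho,u,R)$ is a subsolution if
\begin{itemize}
\item $\rho,u,\nabla u,R$ are continuous on $[0,T]\times\T^d$ and $\rho>0$;
\item for $t>0$, the fields $\rho,u$ are smooth and $R$ is symmetric and positive definite;
\item $\partial_t\rho+\dv(\rho u)=0$ and $\cF(\rho,u)+\dv R=0$ in distributions.
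\end{itemize}
\end{definition}

\begin{theorem}\label{Thm-main}
Assume \eqref{hyp}. Let $(\wt\rho,\wt u,\wt R)$ be a subsolution, $1\le p<6/5$ and $\ve_*>0$. Then there is a weak solution $(\rho,u)$ with initial datum $(\wt\rho,\wt u)(0)$ and with the following properties.
\begin{enumerate}[(i)]
\item Small deviation: $\|\rho-\wt\rho\|_{C_tL^1_x}+\|u-\wt u\|_{C_tL^1_x}\le\ve_*$.
\item Regularity for $d\ge3$: $\rho$ is continuous and positive on $[0,T]\times\T^d$, $u\in C_tW^{1,p}_x$, and
\[
\|\rho-\wt\rho\|_{C_{t,x}}+\|\nabla(u-\wt u)\|_{C_tL^p_x}\le\ve_* .
\]
\item Energy for $d\ge3$: $u\in C((0,T];L^2_x)$ and
\[
\cE[\rho,u](t)=\cE[\wt\rho,\wt u](t)+\frac12\int_{\T^d}\tr\wt R(t,x)\,dx,\qquad 0<t\le T .
\]
If $\wt R(0)=0$, then $u\in C([0,T];L^2_x)$.
\item The case $d=2$: $\rho\le\wt\rho+\ve_*$, $\|\nabla(u-\wt u)\|_{L^p_{t,x}}\le\ve_*$, and
\[
\Big|\int_0^T\!\!\int_{\T^2}\big(\rho|u|^2-\wt\rho|\wt u|^2-\tr\wt R\big)\,dx\,dt\Big|\le\ve_* .
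\]
\end{enumerate}
\end{theorem}

\begin{corollary}[Non-uniqueness from every smooth datum]\label{Cor-non}
Let $\rho_0>0$ and $u_0$ be smooth, and let $1\le p<6/5$. For every $d\ge2$ there are infinitely many weak solutions on $[0,T]$ with datum $(\rho_0,u_0)$. If $d\ge3$, they can be chosen with
\begin{equation}\label{class}
\rho\in C([0,T]\times\T^d),\qquad \min\rho>0,\qquad u\in C([0,T];L^2_x\cap W^{1,p}_x).
\end{equation}
\end{corollary}

\begin{corollary}[Prescribed energy]\label{Cor-energy}
Let $d\ge3$ and let $(\wt\rho,\wt u)$ be a smooth solution on $[0,T]$ with $\wt\rho>0$. Let $\cE_*$ be a continuous function with $\cE_*(0)=\cE[\wt\rho,\wt u](0)$ and $\cE_*>\cE[\wt\rho,\wt u]$ on $(0,T]$. Then there is a weak solution in the class \eqref{class} with the same datum and with energy $\cE_*$. In particular, if $\wt u(0)$ is not constant, infinitely many solutions with this datum have non-increasing energy.
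\end{corollary}

\begin{theorem}[Strong vanishing viscosity limit]\label{Thm-vv}
Let $d\ge3$. Let $(\rho,u)$ be a distributional solution to \eqref{CNS} with $\mu=\nu=0$ on $(0,T)\times\T^d$, with $\rho$ continuous and positive and $u\in C((0,T);L^2_x)$. Let $I\subset(0,T)$ be a compact interval, and let $(\mu_n,\nu_n)\to0$ satisfy \eqref{hyp}. Then there are weak solutions $(\rho_n,u_n)$ to \eqref{CNS} on $I$, with viscosities $(\mu_n,\nu_n)$, such that
\[
(\rho_n,u_n)\to(\rho,u)\quad\text{strongly in } C(I\times\T^d)\times C(I;L^2_x).
\]
\end{theorem}

\medskip\noindent{\bf Comments on main results.}

{\bf (i) Bounded energy.} Corollaries \ref{Cor-non} and \ref{Cor-energy} and Theorem \ref{Thm-vv} are compressible versions of the three conclusions of \cite{BV19}. Compared with \cite{HZ26}, the smooth datum is arbitrary, the velocity attains it strongly in $L^2_x$, and the energy is controlled at every time. On the other hand, our density is only continuous.

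{\bf (ii) The planar case.} The result for $d=2$ applies in particular to the rest state, and so covers the dimension left out in \cite{HZ26}. It is weaker than the result for $d\ge3$: we obtain neither a bound on the energy uniformly in time nor a positive lower bound on the density.

{\bf (iii) The energy inequality.} As in \cite{BV19}, we do not obtain $\nabla u\in L^2_{t,x}$ or the energy inequality with the viscous dissipation term. Our results therefore make no claim about the Lions--Feireisl class.

\medskip\noindent{\bf Distinctions between the incompressible and compressible schemes.}
In an incompressible scheme, any error that is small in $L^1$ becomes positive definite after the pressure is adjusted. For the CNS the sign of the Reynolds stress must be preserved, and this limits concentration. Indeed, if the density is constant, then $M=\rho u\otimes u+R\ge0$ satisfies $\dv\dv M=0$. Testing with a cut-off of the convex function $(r^2+|x|^2)^{1/2}$ gives
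\[
\int_{B_r}\tr M\,dx\lesssim r\int_{\T^d}\tr M\,dx,
\]
an estimate of the type used by Seregin--\v Sver\'ak \cite{SS02}. Thus energy can concentrate on lines but not at points. This rules out the fully concentrated flows of \cite{BV19,BCV22}.

Following \cite{LZZ22}, we recover the missing concentration in time. A temporal building block $g(t)$ would make the energy unbounded, so we use $g(t-x\cdot e/V)$ on a thin tube of direction $e$. The resulting profile travels with speed $V$, like the jets of \cite{BCV22}. Unlike a jet, it is flattened in the direction of motion and is not solenoidal. It carries a bump of density, whose inertia balances the concentrated stress. A bump of small height $\kappa$ turns only a fraction of order $\kappa$ of the stress into kinetic energy, so many generations of pulses are needed. To keep the bumps from adding up, we move the stress, before each generation, into thin channels in which the density has been reset.

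\subsection{Outline of the proof}

Fix $p\in[1,6/5)$, times $0<t_0<t_1<T$, and $J=[t_0,T]$. To treat all dimensions together, we set
\[
\av F(t)=\int_{\T^d}F(t,x)\,dx\quad(d\ge3),\qquad \av F(t)=\int_t^T\!\!\int_{\T^2}F(s,x)\,dx\,ds\quad(d=2).
\]
We write $\|F\|_{X^s}=\sup_J\av{|F|^s}^{1/s}$ and $X=X^1$. For two pairs $(\rho,u)$ and $(\rho',u')$ on $J\times\T^d$, put
\[
\mathrm d(\rho,u;\rho',u')=\|\rho'-\rho\|_{C_tL^1_x}+\|u'-u\|_{C_tL^1_x}+\|\nabla(u'-u)\|_{X^p}.
\]

\begin{theorem}[Main iteration]\label{Thm-iter}
Let $(\rho,u,R)$ be a subsolution and $\delta>0$. There is a subsolution $(\rho',u',R')$, equal to $(\rho,u,R)$ on $[0,t_0]$, such that
\begin{align}
&\av{\tr R'}\le\delta\quad\text{on }[t_1,T],\label{it1}\\
&\mathrm d(\rho,u;\rho',u')\le\delta,\qquad \rho'\le\rho+\delta,\label{it2}\\
&\av{|\sqrt{\rho'}u'-\sqrt\rho u|^2}\le\av{\tr R}+\delta\quad\text{on }[0,T],\label{it3}\\
&|\av{\rho'|u'|^2+\tr R'-\rho|u|^2-\tr R}|\le\delta\quad\text{on }[0,T].\label{it4}
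\end{align}
If $d\ge3$, then in addition
\begin{equation}\label{it5}
\rho'\ge\rho-\delta,\qquad \cE[\rho',u']+\tfrac12\av{\tr R'}=\cE[\rho,u]+\tfrac12\av{\tr R}.
\end{equation}
\end{theorem}

Theorem \ref{Thm-iter} is proved by finitely many moves, each of which may create a small force.

\begin{definition}[Replacements]\label{Def-rep}
A \emph{state} is a triple $(\rho,u,B)$ on $J\times\T^d$, where $\rho>0$ and $u$ are smooth and solve the continuity equation, and $B\ge0$ is a continuous symmetric matrix field. A state $(\rho',u',B')$ is an \emph{$\ve$-replacement} of $(\rho,u,B)$ if $(\rho',u')=(\rho,u)$ near $t=t_0$, the force
\[
f=\cF(\rho',u')-\cF(\rho,u)+\dv(B'-B)
\]
is a continuous function, and
\[
\|f\|_X+\mathrm d(\rho,u;\rho',u')+\sup_J|\av{\rho'|u'|^2+\tr B'-\rho|u|^2-\tr B}|\le\ve .
\]
\end{definition}

Replacements can be composed, and then their errors add. One may also add the same nonnegative matrix field to $B$ and to $B'$. The moves are grouped in two stages.

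{\bf $\bullet$ Concentration stage.} Fix a smooth reference density $\rho_*$ and a number $\kappa$ with $0<5\kappa\le\min_{J\times\T^d}\rho_*$. We call a state $(\rho,u,R)$ \emph{admissible} if $R>0$ and
\begin{equation}\label{adm}
\rho<\rho_*+4\kappa,\qquad\text{and also}\quad\rho>\rho_*-4\kappa\quad\text{if } d\ge3 .
\end{equation}

\begin{proposition}[Concentration]\label{Prop-conc}
For every $\ve>0$, an admissible state $(\rho,u,R)$ has an admissible $\ve$-replacement $(\rho',u',R')$ such that
\[
\av{\tr R'}\le\av{\tr R}+\ve,\qquad \av{\one_{\{\rho'\ge\rho_*+\kappa\}}\tr R'}\le\ve\qquad\text{on }[t_1,T].
\]
\end{proposition}

{\bf $\bullet$ Convex integration stage.} Here a part of a rank-one stress becomes kinetic energy.

\begin{proposition}[Pulses]\label{Prop-pulse}
Let $e\in\mathbb Q^d$ be a unit vector, let $\Lambda>0$, and let $a\ge0$ be a smooth function vanishing near $t=t_0$. Let $(\rho,u,B)$ be a state with $B=\Lambda a^4e\otimes e$, and let $L>\max(\rho+a^4)$. For every $\ve>0$ there is an $\ve$-replacement $(\rho',u',B')$ such that
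\begin{equation}\label{pulse}
-\ve\le\rho'-\rho\le a^4+\ve,\qquad \av{\tr B'}\le\av{\tr B}-\frac\Lambda{2L}\av{a^8}+\ve\quad\text{on }J .
\end{equation}
\end{proposition}

The pulses have speed $V$, width $\rs$ and length $\rp\le\rs$, and are present during a fraction $\tau^{-1}$ of the time. These parameters must satisfy
\begin{subequations}\label{con}
\begin{align}
V^2\rp\rs^{d-1}\tau^{-1}&\simeq1&&\text{(size of the stress)},\label{con1}\\
\tau V^{-1}&\ll1&&\text{(time derivative error)},\label{con2}\\
V^{-1}\rp^{-5/4}&\ll1&&\text{(longitudinal viscous stress)},\label{con3}\\
\rp\rs^{d-4}\tau^{-1}&\ll1&&\text{(transversal viscous stress)}.\label{con4}
\end{align}
\end{subequations}
For $d\ge3$ we can take $\tau=1$, and this is why the energy stays bounded. For $d=3$, condition \eqref{con4} then requires $\rp\ll\rs$. For $d=2$ the conditions are incompatible with $\tau=1$, and we use an undelayed temporal building block as well.

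\medskip\noindent{\bf Organization of the paper.}
Proposition \ref{Prop-conc} is proved in \S\ref{Sec-conc}. The pulses are constructed in \S\ref{Sec-pert}, and Proposition \ref{Prop-pulse} is proved in \S\ref{Sec-stress}. The main results follow in \S\ref{Sec-proof}. Appendix \ref{App} contains three auxiliary lemmas.

\medskip\noindent{\bf Notations.}
Inequalities between symmetric matrices are meant in the sense of quadratic forms. A bar over a periodic function denotes its mean. For small $s>0$, $\chi_s$ is a smooth $1$-periodic function with values in $[0,1]$, equal to $1$ on $[-s,s]$ and supported in $[-2s,2s]+\Z$. We fix $\chi\in C^\infty(J;[0,1])$ which vanishes near $t_0$ and equals $1$ on $[t_1,T]$. The operator $\Delta^{-1}$ acts on the mean-free part of a function.

\section{Concentrating the Reynolds stress}\label{Sec-conc}

Let $(\rho,u,R)$ be admissible. Let $\Phi$ be the inverse flow of $u$, defined by
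\[
(\partial_t+u\cdot\nabla)\Phi=0,\qquad\Phi(t_0,x)=x .
\]
We first reset the density along finitely many material curves.

\begin{lemma}[Channels]\label{Lem-chan}
Let $\Sigma\subset\T^d$ be a finite union of closed geodesics and let $\ve>0$. There is an $\ve$-replacement $(\rho',u',N_0)$ of $(\rho,u,0)$ such that $\|N_0\|_X\le\ve$, $\rho'$ satisfies \eqref{adm}, and
\begin{equation}\label{chan}
\rho'(t,x)<\rho_*(t,x)+\kappa\qquad\text{if } t\ge t_1\text{ and }\Phi(t,x)\in\Sigma .
\end{equation}
\end{lemma}

In the proof, $\ell\to0$ is the thickness of the channels, and constants are independent of $\ell$. We use that every state satisfies
\begin{equation}\label{noncons}
\cF(\rho,u)=\rho(\partial_tu+u\cdot\nabla u)+\nabla P(\rho)-\dv\bS(u).
\end{equation}

\subsection{Channels in dimension $d\ge3$}
Let $\Upsilon\in C^\infty(\T^d;[0,1])$ equal $1$ on $\Sigma$, be supported in the $\ell$-neighborhood of $\Sigma$, and satisfy $|\nabla^k\Upsilon|\lesssim\ell^{-k}$. Its support has measure $\lesssim\ell^2$. Put
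\[
b=\chi(\rho_*-\rho),\qquad\vartheta=b\,\Upsilon(\Phi),\qquad S=\partial_t\vartheta+\dv(\vartheta u)=\Upsilon(\Phi)\big(\partial_tb+\dv(bu)\big).
\]
With $\bar\vartheta(t)=\int\vartheta\,dx$, define
\[
\rho'=\rho+\vartheta-\bar\vartheta,\qquad j=\bar\vartheta u-\nabla\Delta^{-1}S,\qquad w=j/\rho',\qquad u'=u+w,\qquad N_0=0 .
\]
The function $\rho+\vartheta$ is a convex combination of $\rho$ and $\rho_*$, and $|\bar\vartheta|+|\partial_t\bar\vartheta|\lesssim\ell^2$. Hence \eqref{adm} and \eqref{chan} hold for small $\ell$. The continuity equation holds because $\rho'u'=(\rho+\vartheta)u-\nabla\Delta^{-1}S$ and $\int S\,dx=\partial_t\bar\vartheta$.

The following estimates are uniform in $t$. We have $\|S\|_{L^s}\lesssim\ell^{2/s}$ and $\|\nabla_{t,x}S\|_{L^{3/2}}\lesssim\ell^{1/3}$. The Calder\'on--Zygmund and Morrey inequalities give
\[
\|j\|_{L^\infty}+\|\nabla j\|_{L^2}+\|\partial_tj\|_{L^1}+\|\nabla^2j\|_{L^1}\to0 .
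\]
Moreover, $\rho'\ge\kappa$ and $\|\nabla_{t,x}\rho'\|_{L^2}+\|\nabla^2\rho'\|_{L^1}\lesssim1$. By the Leibniz rule,
\[
\|w\|_{L^\infty}+\|\nabla w\|_{L^2}+\|\partial_tw\|_{L^1}+\|\nabla^2w\|_{L^1}\to0 .
\]
Finally, $\|\rho'-\rho\|_{W^{1,1}}\lesssim\ell$, so $\nabla P(\rho')\to\nabla P(\rho)$ in $L^1$. By \eqref{noncons}, all the quantities in Definition \ref{Def-rep} tend to zero. This proves Lemma \ref{Lem-chan} for $d\ge3$.

\subsection{Channels in dimension $d=2$}
In the plane the viscous force of a channel is not small. We therefore only rarefy the fluid, which produces a stress of the good sign.

\emph{Claim.} Let $(\rho,u,0)$ be any state and let $I\subset(t_0,t_1)$ be an open interval. Let $\varphi:J\times\T^2\to\T$ be smooth, with $\nabla\varphi\ne0$, and with $(\partial_t+u\cdot\nabla)\varphi=0$ for $t\ge\inf I$. Then there is an $\ve$-replacement $(\rho',u',N_0)$ such that $\|N_0\|_X\le\ve$, $u'=u$ for $t\notin I$, and
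\[
\log(\rho'/\rho)\le\ve\ \text{ everywhere},\qquad\log(\rho'/\rho)\le\ve-1\ \text{ on }\{t\ge t_1,\ \varphi=0\}.
\]

The claim implies the lemma. Each geodesic in $\Sigma$ has the form $\{k\cdot y=c\bmod1\}$ with $k\in\Z^2\setminus\{0\}$. We apply the claim to the functions $\varphi=k\cdot\Phi-c$ one after another, on disjoint intervals $I$ taken in increasing order. At each application the current velocity equals the original one for $t\ge\inf I$, as required. If the errors are small enough, the final density satisfies \eqref{adm}, and $\rho'<\rho/2<\rho_*$ on the set in \eqref{chan}.

To prove the claim, take $0\le b\in C_c^\infty(I)$ with $\int b=1$. Let $H(s)=\int_0^s(\chi_\ell-\bar\chi_\ell)$. This function is periodic and of size $O(\ell)$. With $\mathbf n=\nabla\varphi/|\nabla\varphi|$, put
\[
w=b(t)H(\varphi)\frac{\nabla\varphi}{|\nabla\varphi|^2}=O(\ell),\qquad\text{so that}\qquad\nabla w=b\,\chi_\ell(\varphi)\,\mathbf n\otimes\mathbf n+O(\ell).
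\]
Let $u'=u+w$, and let $\rho'$ solve the continuity equation for $u'$ with $\rho'(t_0)=\rho(t_0)$. Write $D_t'=\partial_t+u'\cdot\nabla$. For $t\ge\inf I$,
\[
D_t'\varphi=bH(\varphi),\qquad D_t'\log(\rho'/\rho)=-\dv w-w\cdot\nabla\log\rho=-b\,\chi_\ell(\varphi)+O(\ell).
\]
Thus $\varphi$ changes by $O(\ell)$ along the trajectories of $u'$, and the set $\{\varphi=0\}$ is invariant. It follows that $-1-C\ell\le\log(\rho'/\rho)\le C\ell$. Moreover, $\log(\rho'/\rho)$ equals $-1+O(\ell)$ on $\{t\ge t_1,\varphi=0\}$, and it is $O(\ell)$ where $\operatorname{dist}(\varphi,0)\ge C\ell$. In particular, $\|\rho'-\rho\|_{C_tL^1_x}\lesssim\ell$.

Now set
\[
N_0=\big(P(\rho)-P(\rho')\big)\Id+\bS(w)+C_0\chi_\ell(\varphi)\,\mathbf n^\perp\otimes\mathbf n^\perp+C_0\ell\,\Id .
\]
Since $P$ is nondecreasing, $P(\rho)-P(\rho')\ge-C\ell$. Also
\[
\bS(w)=b\,\chi_\ell(\varphi)\big((2\mu+\nu)\,\mathbf n\otimes\mathbf n+\nu\,\mathbf n^\perp\otimes\mathbf n^\perp\big)+O(\ell),
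\]
and $2\mu+\nu>0$. Hence $N_0\ge0$ for a large constant $C_0$, and $\|N_0\|_X\lesssim\ell$. By \eqref{noncons} and $\mathbf n^\perp\cdot\nabla\varphi=0$, the force equals
\[
(\rho'-\rho)(\partial_tu+u\cdot\nabla u)+\rho'(w\cdot\nabla u+D_t'w)+C_0\chi_\ell(\varphi)\dv(\mathbf n^\perp\otimes\mathbf n^\perp).
\]
It is $O(\ell)$ in $X$, because $D_t'w=O(\ell)$. The remaining quantities in Definition \ref{Def-rep} are $O(\ell^{1/p})$. This proves the claim and Lemma \ref{Lem-chan}. \qed

\subsection{Proof of Proposition \ref{Prop-conc}}
We concentrate the stress on Mikado tubes in Lagrangian coordinates, as in \cite{DaS17}. Let $A=(\nabla\Phi)^{-1}$. Lemma \ref{Lem-geo}, applied to $A^{-1}RA^{-\top}$, gives
\[
R=R_0+\sum_ka_k\,\xi_k\otimes\xi_k,\qquad\xi_k=Ae_k,\qquad 0<R_0\le\ve\,\Id,
\]
with finitely many smooth $a_k\ge0$ and rational unit vectors $e_k$. For $\sigma\in\mathbb N$, the set $\Sigma_k=\R e_k+\sigma^{-1}\Z^d$ is a finite union of closed geodesics in $\T^d$. Apply Lemma \ref{Lem-chan} with $\Sigma=\bigcup_k\Sigma_k$. By compactness, \eqref{chan} remains true when $\Sigma$ is replaced by some neighborhood $U$.

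Choose smooth functions $\Theta_k\ge0$ of mean one which are supported in $U$, are $\sigma^{-1}\Z^d$-periodic, and satisfy $e_k\cdot\nabla\Theta_k=0$. Put
\[
R^\sharp=R_0+\sum_ka_k\,\Theta_k(\Phi)\,\xi_k\otimes\xi_k .
\]
Since $\xi_k\cdot\nabla(\Theta_k(\Phi))=0$, we have
\[
\dv(R^\sharp-R)=\sum_k(\Theta_k(\Phi)-1)\dv(a_k\,\xi_k\otimes\xi_k).
\]
As $\|\Theta_k-1\|_{L^1}\le2$, Lemma \ref{Lem-osc} gives $N\ge0$ with
\[
\|N\|_X+\|\dv(R^\sharp+N-R)\|_X+\sup_J|\av{\tr R^\sharp-\tr R}|\le C\sigma^{-1}.
\]
Here $C$ is independent of $\sigma$ and of the $\Theta_k$, so we may take $\sigma\ge C/\ve$ at the outset.

Set $R'=R^\sharp+N+N_0>0$. On the set $\{t\ge t_1,\ \rho'\ge\rho_*+\kappa\}$ we have $R'=R_0+N+N_0$. All conclusions now hold with a fixed multiple of $\ve$, which suffices. \qed

\section{Density and momentum perturbations}\label{Sec-pert}

In this section and the next, the data of Proposition \ref{Prop-pulse} are fixed. We choose first a large integer $\sigma$, then a small $\eta>0$, and finally let $r\to0$. Constants in $\lesssim$ may depend on the data and on $\sigma$, but not on $\eta$ or $r$. The symbol $o(1)$ refers to $r\to0$, uniformly in $(t,x)$. Constants in $O(\sigma^{-1})$ depend only on the data.

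\subsection{Spatial and temporal building blocks}
Set
\begin{equation}\label{par}
\rs=r,\qquad\rp=\frac r{|\log r|},\qquad\tau=1\ \ (d\ge3),\qquad\tau=r^{-3/2}\ \ (d=2).
\end{equation}
Fix $\psi\in C_c^\infty((-1,1);[0,1])$ with $(\int\psi^8/\int\psi^4)^{d+1}\ge1/2$. Let $\psi_s$ be the $1$-periodic extension of $\psi(\cdot/s)$.

By means of a rational reflection, complete $e_1=e$ to an orthonormal basis $e_1,\dots,e_d$ of rational vectors, with common denominator $n_0$. Components and partial derivatives refer to this basis. The symbols $\nabla_\perp$, $\Delta_\perp$ and $\Id_\perp=\Id-e\otimes e$ refer to the directions $e_2,\dots,e_d$. With $\lambda=n_0\sigma$, the fast variables are
\[
y_1=\lambda(e\cdot x-Vt),\qquad y_i=\lambda\,e_i\cdot x\quad(i\ge2).
\]
The map $x\mapsto y$ from $\T^d$ to $\T^d$ preserves Lebesgue measure and is $\sigma^{-1}\Z^d$-periodic.

The delayed temporal building block, its corrector, and the spatial building block are
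\[
g=\psi_{\rp}^4(y_1),\qquad h=\int_0^{y_1}(\psi_{\rp}^4(s)-\bar g)\,ds,\qquad\phi=\prod_{i\ge2}\psi_{\rs}^4(y_i).
\]
The pair $(g,h)$ plays the role of $(g_{(\tau)}^2,h_{(\tau)})$ in \cite{LZZ22}. Note that $|h|\le\bar g\lesssim\rp$. The undelayed block is $\beta(t)=\psi_{1/\tau}(\sigma t)$ if $d=2$, and $\beta=1$ if $d\ge3$. We define
\begin{equation}\label{V}
\Gamma=\frac{\beta^4}{\overline{\beta^4}},\qquad V=\Big(\frac\Lambda{\bar g\,\bar\phi\,\overline{\beta^4}}\Big)^{1/2}.
\end{equation}
Then $V\simeq r^{-d/2}|\log r|^{1/2}$ for $d\ge3$, and $V\simeq r^{-7/4}|\log r|^{1/2}$ for $d=2$. Hence \eqref{con1} holds, and the left-hand sides of \eqref{con2}--\eqref{con4} tend to zero. In particular, for small $r$,
\begin{equation}\label{order}
\tau\le V,\qquad\rs^{-1}\le\rp^{-1}\le V .
\end{equation}

\subsection{Temporal concentration of the stress}
For $d\ge3$ put $(\hat\rho,\hat u)=(\rho,u)$. For $d=2$ we first replace $B$ by $\Gamma B$, using a non-solenoidal temporal corrector as in \cite{LQZZ22}. Let $H$ be the mean-free $\sigma^{-1}$-periodic solution of $\partial_t^2H=\Gamma-1$. Then $|H|+|\partial_tH|=O(\sigma^{-1})$. Define
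\[
Z^{(o)}=-H\dv B,\qquad\hat\rho=\rho-\dv Z^{(o)},\qquad\hat\rho\hat u=\rho u+\partial_tZ^{(o)} .
\]
The continuity equation holds, and $(\hat\rho,\hat u)-(\rho,u)=O(\sigma^{-1})$ in $C_tC^k_x$ for every $k$. Moreover,
\[
\partial_t^2Z^{(o)}+\dv(\Gamma B-B)=O(\sigma^{-1}),\qquad\av{(\Gamma-1)\tr B}=O(\sigma^{-1}),
\]
the latter by an integration by parts in time. Thus, in every dimension,
\begin{equation}\label{hat}
(\hat\rho,\hat u,\Gamma B)\ \text{is an $\ve$-replacement of}\ (\rho,u,B),\quad|\hat\rho-\rho|\le\min\{\ve,\rho/2\},\quad\hat\rho+a^4\le L,
\end{equation}
once $\sigma$ is large, independently of $r$. For $l\le2$ and all $k$ we also have
\begin{equation}\label{slow}
|\partial_t^l\nabla^k\hat\rho|+|\partial_t^l\nabla^k(\beta a)|\lesssim\tau^l,\qquad|\nabla^k\hat u|\lesssim1 .
\end{equation}

\subsection{The perturbations}
Let
\[
\alpha=(\beta a)^4,\qquad\zeta=\beta a\,\psi_{\rp}(y_1)\prod_{i\ge2}\psi_{\rs}(y_i),\qquad\theta=\zeta^4=\alpha g\phi,\qquad\Omega=\frac\theta{\hat\rho+\theta}.
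\]
The density bump will be $\theta$, and the velocity of the pulse will be close to $V\Omega e$.

Regard $\Omega$ as a function of the independent variables $(t,x,y)$. Let $\bar\Omega$ be its mean in $y_1$, and let $W=\int_0^{y_1}(\Omega-\bar\Omega)$, which is periodic in $y$. We then substitute $y=y(t,x)$. A subscript $t$ denotes the time derivative taken before this substitution, while $\partial_t,\partial_1,\nabla_\perp$ are taken after it.

We define the new fields by
\begin{equation}\label{Z}
Z=-\frac1\lambda\,\alpha h\phi\,e+\frac\nu{\lambda V}\nabla_\perp W,\qquad\rho'=\hat\rho-\dv Z,\qquad\rho'u'=\hat\rho\hat u+\partial_tZ .
\end{equation}
They solve the continuity equation and agree with $(\rho,u)$ near $t_0$. The second term of $Z$ will cancel the transversal part of the stress $\nu(\dv u')\Id$. Differentiating, we find
\begin{equation}\label{new}
\rho'=\hat\rho+\theta+q,\qquad\rho'u'=\hat\rho\hat u+V(\theta+b)e-\nu\nabla_\perp\Omega+j,
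\end{equation}
with the correctors
\[
q=-\alpha\bar g\phi+\frac{\partial_1\alpha}\lambda h\phi-\frac\nu{\lambda V}\Delta_\perp W,\qquad
b=-\alpha\bar g\phi-\frac{\partial_t\alpha}{\lambda V}h\phi,\qquad
j=\nu\nabla_\perp\Big(\bar\Omega+\frac{W_t}{\lambda V}\Big).
\]
Since $\theta/\rho'=\Omega-\Omega q/\rho'$, the velocity perturbation $w=u'-\hat u$ is
\begin{equation}\label{w}
w=V\Omega e-\nu\frac{\nabla_\perp\Omega}{\rho'}+\frac{Vb}{\rho'}e+z,\qquad
z=\frac{j-q\hat u}{\rho'}-V\Omega\frac q{\rho'}e-\frac{\theta\hat u}{\rho'} .
\end{equation}

\subsection{Estimates of the perturbations}
The tubes and the pulses occupy the sets
\[
\cT=\{t\in\operatorname{supp}\beta,\ \operatorname{dist}(y_i,\Z)\le\rs\text{ for } i\ge2\},\qquad\cP=\cT\cap\{\operatorname{dist}(y_1,\Z)\le\rp\}.
\]
We measure all terms by the weights
\[
\fm_0=\one_\cP+\rp\one_\cT,\qquad\fm_k=\zeta^k+\rp\one_\cT\quad(k=2,3,4),\qquad\fe=V\fm_0+\rs^{-2}\fm_2 ,
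\]
and we put $K=V+\rs^{-2}$. Then $\fm_4\lesssim\fm_3\lesssim\fm_2\lesssim\fm_0$ and $\fe\lesssim K\fm_0$. By \eqref{con1}, for $s\ge1$,
\begin{equation}\label{mnorm}
\|\fm_0\|_{X^s}\lesssim V^{-2/s},\qquad\sup_J\|\fm_0(t)\|_{L^1}\lesssim\tau V^{-2}.
\end{equation}

\begin{lemma}[Estimates of perturbations]\label{Lem-pert}
Write $w=w_1e+w_\perp$ with $w_\perp\perp e$. Then $q=o(1)$, and
\begin{align}
&|w_1-V\Omega|\lesssim o(1)V\theta+V\rp\one_\cT,\qquad|w_\perp|\lesssim\rs^{-1}\fm_3,\label{e1}\\
&|\partial_1w_1-V\partial_1\Omega|+|\nabla_\perp w_\perp|\lesssim\fe,\qquad|\partial_1\Omega|\lesssim\rp^{-1}\fm_3,\label{e2}\\
&|\nabla_\perp w_1|+|\partial_1w_\perp|\lesssim\fe+V\rs^{-1}\fm_2 .\label{e3}
\end{align}
Moreover, $|w|+|\rho'-\hat\rho|\lesssim V\fm_0$ and $\mathrm d(\hat\rho,\hat u;\rho',u')=o(1)$.
\end{lemma}

\begin{proof}
By \eqref{slow}, $|\partial_1^l\nabla_\perp^k\zeta|\lesssim\rp^{-l}\rs^{-k}\one_\cP$. Hence
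\begin{equation}\label{Om}
|\partial_1^l\nabla_\perp^k\theta|+|\partial_1^l\nabla_\perp^k\Omega|\lesssim\rp^{-l}\rs^{-k}\zeta^{4-l-k},\qquad l+k\le2 .
\end{equation}

Call $F$ a \emph{wake of size} $M$ if, for all $k\ge0$,
\[
|\nabla_\perp^kF|\lesssim M\rs^{-k}\rp\one_\cT,\qquad|\partial_1\nabla_\perp^kF|\lesssim M\rs^{-k}\fm_0 .
\]
The functions $g$ and $\Omega$ are supported in a $y_1$-interval of length $2\rp$. So, by \eqref{slow}, the functions $\alpha\bar g\phi$, $(\partial_1\alpha)h\phi$, $\bar\Omega$ and $W$ are wakes of size $1$, while $(\partial_t\alpha)h\phi$ and $W_t$ are wakes of size $\tau$. Applying $\nabla_\perp$ multiplies the size by $\rs^{-1}$. In view of \eqref{order}, it follows that
\[
b,\ j,\ q\quad\text{are wakes of sizes}\quad1,\ \ \rs^{-1},\ \ K/V\le2\rs^{-1},\quad\text{respectively.}
\]
In particular $|q|\lesssim\rp/\rs=o(1)$, so $\rho'$ is bounded above and below uniformly in $r$. Also $|\partial_1\rho'|\lesssim1+\rp^{-1}\one_\cP$ and $|\nabla_\perp\rho'|\lesssim\rs^{-1}$. Hence every wake $F$ of size $M$ satisfies
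\begin{equation}\label{wake}
|\partial_1(F/\rho')|\lesssim M\fm_0,\qquad|\nabla_\perp(F/\rho')|\lesssim M\rs^{-1}\rp\one_\cT .
\end{equation}

Estimate \eqref{e1} can now be read off from \eqref{w}. For the derivatives we go through the four terms of $w$.

The term $V\Omega e$ contributes $V\partial_1\Omega$ to $\partial_1w_1$, and $O(V\rs^{-1}\zeta^3)$ to $\nabla_\perp w_1$.

The second term is orthogonal to $e$. By \eqref{Om}, its transversal derivatives are $O(\rs^{-2}\zeta^2)$, and its $\partial_1$-derivative is $O(\rp^{-1}\rs^{-1}\zeta^2)=O(V\rs^{-1}\fm_2)$.

The third term is parallel to $e$. By \eqref{wake}, its $\partial_1$-derivative is $O(V\fm_0)$, and its transversal derivatives are $O(V\rs^{-1}\rp\one_\cT)$.

Finally, $j-q\hat u$ is a wake of size $\rs^{-1}$. The three terms of $z$ therefore give
\[
|\nabla z|\lesssim\big(\rs^{-1}\fm_0+\rs^{-2}\rp\one_\cT\big)+K\zeta^3+\rp^{-1}\one_\cP\lesssim\fe .
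\]
This proves \eqref{e2} and \eqref{e3}.

These bounds and \eqref{order} yield $|w|+|\rho'-\hat\rho|\lesssim V\fm_0$ and $|\nabla w|\lesssim V\rp^{-1}\fm_0$. By \eqref{mnorm},
\[
\mathrm d(\hat\rho,\hat u;\rho',u')\lesssim\tau V^{-1}+V^{1-2/p}\rp^{-1}.
\]
The right-hand side tends to zero, because $V\gtrsim r^{-3/2}$ and $p<6/5$.
\end{proof}

\section{The Reynolds stress}\label{Sec-stress}

\subsection{Decomposition of the stress}
Differentiating the first term of $Z$ twice in time, we obtain
\[
\partial_t^2\big(-\lambda^{-1}\alpha h\phi\,e\big)=-\dv(V^2\theta\,e\otimes e)+V^2g\phi\,(\partial_1\alpha)\,e+f_{\rm tem},
\]
where
\[
f_{\rm tem}=\big(2V(\partial_t\alpha)(g-\bar g)-\lambda^{-1}(\partial_t^2\alpha)h\big)\phi\,e .
\]
By \eqref{V},
\[
V^2g\phi\,(\partial_1\alpha)\,e=\dv(\Gamma B)+G\dv B,\qquad G=\Gamma\Big(\frac{g\phi}{\bar g\,\bar\phi}-1\Big).
\]
The second term of $Z$ is the divergence of $\nu(\lambda V)^{-1}W\,\Id_\perp$. Therefore
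\begin{equation}\label{identity}
\cF(\rho',u')-\cF(\hat\rho,\hat u)+\dv\big(V^2\theta(1-\Omega)\,e\otimes e-E-\Gamma B\big)=G\dv B+f_{\rm tem},
\end{equation}
where $E=E^{\rm con}+E^{\rm pre}+E^{\rm vis}$ and
\begin{align*}
E^{\rm con}&=\rho'u'\otimes u'-\hat\rho\hat u\otimes\hat u-V^2\theta\Omega\,e\otimes e,\\
E^{\rm pre}&=\big(P(\rho')-P(\hat\rho)\big)\Id,\\
E^{\rm vis}&=\frac\nu{\lambda V}(\partial_t^2W)\,\Id_\perp-\bS(w).
\end{align*}

\subsection{Estimates of the errors}

\begin{lemma}\label{Lem-E}
For every $\eta>0$ there is $C_\eta$ such that, for small $r$,
\begin{equation}\label{Ebound}
\pm E\le\eta V^2\fm_4\,e\otimes e+C_\eta K\fm_0\,\Id_\perp .
\end{equation}
The same bound holds for $E^{\rm con}$.
\end{lemma}

\begin{proof}
Young's inequality gives $\fm_k\lesssim\rp^{k/4-1}\fm_4$ for $k=0,2,3$. Hence, by \eqref{con3},
\begin{equation}\label{young}
\fe+V\rp^{-1}\fm_3\lesssim\big(V\rp^{-1}+\rp^{-5/2}+V\rp^{-5/4}\big)\fm_4=o(1)V^2\fm_4 .
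\end{equation}
We show that each of the three errors, denoted by $Q$, satisfies
\begin{equation}\label{block}
|Q_{11}|\le o(1)V^2\fm_4,\qquad|Q_{1i}|\lesssim\fe+V\rs^{-1}\fm_2,\qquad|Q_{ik}|\lesssim\fe\qquad(i,k\ge2).
\end{equation}
By \eqref{young}, every matrix of size $O(\fe)$ satisfies \eqref{block}.

{\bf (i) Pressure error.} We have $|E^{\rm pre}|\lesssim|\rho'-\hat\rho|\lesssim\fe$.

{\bf (ii) Convective error.} By Lemma \ref{Lem-pert},
\[
E^{\rm con}=\rho'w\otimes w-V^2\theta\Omega\,e\otimes e+O(\fe).
\]
From \eqref{e1} we get $|w_1|\lesssim V\fm_4$, $|w_1||w_\perp|\lesssim V\rs^{-1}\fm_2$ and $|w_\perp|^2\lesssim\fe$. Since $(\hat\rho+\theta)\Omega^2=\theta\Omega$, we also get
\[
|\rho'w_1^2-V^2\theta\Omega|\le|q|V^2\Omega^2+\rho'|w_1-V\Omega|\,|w_1+V\Omega|\le o(1)V^2\fm_4 .
\]

{\bf (iii) Viscous error.} By \eqref{e2}, $|E^{\rm vis}_{11}|\lesssim V\rp^{-1}\fm_3+\fe$, which is controlled by \eqref{young}. The entries $E^{\rm vis}_{1i}=-\mu(\partial_iw_1+\partial_1w_i)$ are controlled by \eqref{e3}. For the remaining entries, \eqref{slow} and $\tau\le V$ give
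\[
\frac{\partial_t^2W}{\lambda V}=\lambda V\partial_{y_1}\Omega-2(\Omega_t-\bar\Omega_t)+\frac{W_{tt}}{\lambda V}=V\partial_1\Omega+O(V\fm_0).
\]
Thus, by \eqref{e2},
\[
E^{\rm vis}_{ik}=\nu(V\partial_1\Omega-\partial_1w_1)\delta_{ik}+O(|\nabla_\perp w_\perp|+V\fm_0)=O(\fe).
\]

This proves \eqref{block}. Now $\fm_2^2\lesssim\fm_4\fm_0$, $\fe\lesssim K\fm_0$ and $\fe\lesssim V^2\fm_4$. So \eqref{block} implies
\[
|Q_{1i}|^2\lesssim(V^2\fm_4)(K\fm_0),\qquad|Q_{ik}|\lesssim K\fm_0 ,
\]
and \eqref{Ebound} follows from Young's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{Prop-pulse}}
The part $\eta V^2\theta\,e\otimes e$ of \eqref{Ebound} will be absorbed by the stress that remains inside the pulse. For the rest we use a divergence-free positive majorant, a device also employed in \cite{HZ26}. Let $\beta_*=\chi_{1/\tau}(\sigma t)$ if $d=2$, and $\beta_*=1$ otherwise. Define
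\[
D=\beta_*\Big[\eta V^2\rp\prod_{k\ge2}\chi_{\rs}(y_k)\,e\otimes e+C_\eta K\big(\chi_{\rp}(y_1)+\rp\big)\sum_{i\ge2}\ \prod_{k\ge2,\,k\ne i}\chi_{\rs}(y_k)\,e_i\otimes e_i\Big].
\]
The coefficient of $e_i\otimes e_i$ does not depend on $y_i$, so $\dv D=0$. By \eqref{Ebound},
\begin{equation}\label{dom}
\pm E,\ \pm E^{\rm con}\le\eta V^2\theta\,e\otimes e+D .
\end{equation}
By \eqref{con1}, \eqref{con3} and \eqref{con4},
\[
\|D\|_X\lesssim\eta+C_\eta K\rp\rs^{d-2}\tau^{-1}\lesssim\eta+C_\eta\big((V\rs)^{-1}+\rp\rs^{d-4}\tau^{-1}\big)=\eta+o(1).
\]
Also $\|V^2\theta\|_X\lesssim1$ by \eqref{mnorm}. Choosing $\eta$ and then $r$ small, we therefore obtain
\begin{equation}\label{small}
\|\tr D\|_X+\|\tr E\|_X+\|\tr E^{\rm con}\|_X\le\ve .
\end{equation}

Next we treat the right-hand side of \eqref{identity}. We have $|f_{\rm tem}|\lesssim V\tau\fm_0$, and so $\|f_{\rm tem}\|_X\lesssim\tau/V=o(1)$. The function $G(t,\cdot)$ is mean-free and $\sigma^{-1}\Z^d$-periodic, and $\|G(t)\|_{L^1}\le2\Gamma(t)$. Lemma \ref{Lem-osc}, with $\Phi$ the identity, gives $N\ge0$ such that
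\[
\|N\|_X+\|G\dv B+\dv N\|_X=O(\sigma^{-1}).
\]
The new stress is
\[
B'=V^2\theta(1-\Omega)\,e\otimes e-E+D+N .
\]
By \eqref{hat}, $1-\Omega\ge\min\rho/(2L)$. We take $\eta$ below this number, and then \eqref{dom} shows that $B'\ge0$. By \eqref{identity}, the force created in passing from $(\hat\rho,\hat u,\Gamma B)$ to $(\rho',u',B')$ has norm $O(\sigma^{-1})+o(1)$.

It remains to compute the energy. We average in space by Lemma \ref{Lem-osc}(i) and, if $d=2$, over the periods of $\beta$. By \eqref{V} and the choice of $\psi$,
\[
\av{V^2\theta}=\av{\Gamma\tr B}+O(\sigma^{-1})=\av{\tr B}+O(\sigma^{-1}),\qquad\av{V^2\theta^2}\ge\frac\Lambda2\av{a^8}-O(\sigma^{-1}).
\]
The definitions of $E^{\rm con}$ and $B'$ give
\[
\rho'|u'|^2-\hat\rho|\hat u|^2+\tr B'=V^2\theta+\tr(E^{\rm con}-E+D+N).
\]
Together with \eqref{hat}, \eqref{small} and Lemma \ref{Lem-pert}, this shows that $(\rho',u',B')$ is a $3\ve$-replacement of $(\rho,u,B)$, provided $\sigma$ is large and $r$ is small. Since $\Omega\ge\theta/L$,
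\[
\av{\tr B'}\le\av{V^2\theta}-L^{-1}\av{V^2\theta^2}+\ve+O(\sigma^{-1})\le\av{\tr B}-\frac\Lambda{2L}\av{a^8}+2\ve .
\]
Finally, $0\le\theta\le a^4$ and $q=o(1)$. So \eqref{hat} and \eqref{new} give $-2\ve\le\rho'-\rho\le a^4+2\ve$. As $\ve$ is arbitrary, the proposition follows. \qed

\section{Proof of main results}\label{Sec-proof}

\subsection{Proof of the main iteration in Theorem \ref{Thm-iter}}
We first combine the two stages. Let $L=\max\rho_*+4\kappa$.

\begin{lemma}[Contraction]\label{Lem-contr}
For every $\ve>0$, an admissible state $(\rho,u,R)$ has an admissible $\ve$-replacement $(\rho',u',R')$ with
\[
\av{\tr R'}\le\Big(1-\frac\kappa{2L}\Big)\av{\tr R}+\ve\quad\text{on }[t_1,T].
\]
\end{lemma}

\begin{proof}
It suffices to prove this with $C(d,T)\ve$ in place of $\ve$. By Proposition \ref{Prop-conc}, we may assume that
\begin{equation}\label{good}
\av{\one_{\{\rho\ge\rho_*+\kappa\}}\tr R}\le\ve\quad\text{on }[t_1,T].
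\end{equation}

By Lemma \ref{Lem-geo}, $R=R_0+\sum_ka_k\,e_k\otimes e_k$ with $R_0>0$ and $\tr R_0\le\ve$. We cut the $a_k$ into layers of a small height $\Lambda\kappa$. Let $S\in C^\infty(\R;[0,1])$ vanish on $(-\infty,0]$ and equal $1$ on $[1,\infty)$. For integers $l\ge1$ put $c_{k,l}=S(a_k/(\Lambda\kappa)-l)$. Only finitely many of these functions are nonzero, and
\[
a_k-2\Lambda\kappa\le\Lambda\kappa\sum_lc_{k,l}^8\le\Lambda\kappa\sum_lc_{k,l}^4\le a_k .
\]
Relabel the pairs $(c_{k,l},e_k)$ as $(c_i,e_i)$, $1\le i\le I$. For small $\Lambda$,
\begin{equation}\label{layers}
\Lambda\kappa\sum_ic_i^4\,e_i\otimes e_i\le R-R_0,\qquad\Lambda\kappa\sum_ic_i^8\ge\tr R-2\ve .
\end{equation}

Start from $(\rho^0,u^0)=(\rho,u)$. Given $(\rho^{i-1},u^{i-1})$ satisfying \eqref{adm}, put
\[
z_i=S\Big(\frac{\rho_*+3\kappa-\rho^{i-1}}\kappa\Big),\qquad a=\kappa^{1/4}\chi c_iz_i,\qquad B_i=\Lambda a^4e_i\otimes e_i .
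\]
We have $a^4\le\kappa$, and $a=0$ where $\rho^{i-1}\ge\rho_*+3\kappa$. Hence $\rho^{i-1}+a^4<\rho_*+4\kappa\le L$. Proposition \ref{Prop-pulse} gives an $\ve_i$-replacement $(\rho^i,u^i,B_i')$ of $(\rho^{i-1},u^{i-1},B_i)$. If $\ve_i$ is small, then $\rho^i$ satisfies \eqref{adm}, by \eqref{pulse}. We also require $\sum_i\ve_i\le\ve'$, where $\ve'\le\ve$ and $\ve'\max\tr R\le\kappa\ve$.

Set $(\rho',u')=(\rho^I,u^I)$ and $R'=R+\sum_i(B_i'-B_i)$. Then $R'\ge R_0>0$ by \eqref{layers}, so we have an admissible $\ve$-replacement. By \eqref{pulse},
\[
\av{\tr R'}\le\av{\tr R}-\frac\kappa{2L}\Big\langle\Lambda\kappa\sum_ic_i^8z_i^8\Big\rangle+\ve\quad\text{on }[t_1,T].
\]
All the $z_i$ equal $1$ at the points where $\rho<\rho_*+\kappa$ and $\sum_i|\rho^i-\rho^{i-1}|\le\kappa$. At each time, the second condition fails on a set of measure at most $\ve'/\kappa$. By \eqref{good} and \eqref{layers}, the large bracket is therefore at least $\av{\tr R}-C\ve$.
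\end{proof}

Now let $(\rho,u,R)$ and $\delta$ be as in Theorem \ref{Thm-iter}. Take $\rho_*=\rho$ and $5\kappa=\min\{\delta,\min\rho\}$. Choose $\ve_0>0$ such that $R>\ve_0\Id$ on $J\times\T^d$ and $\av{d\ve_0}\le\delta/4$. Below, $\ve$ is small and $C$ is independent of $\ve$.

\emph{Step 1: reducing the stress.} Fix $n$ with $(1-\kappa/(2L))^n\|\tr R\|_X\le\delta/4$. Apply Lemma \ref{Lem-contr} $n$ times, with error $\ve/n$, starting from $(\rho,u,R-\ve_0\Id)$. Then add $\ve_0\Id$ back. We obtain an admissible $\ve$-replacement $(\rho^\flat,u^\flat,R^\flat)$ of $(\rho,u,R)$ with
\[
R^\flat\ge\ve_0\Id,\qquad\av{\tr R^\flat}\le\delta/2+\ve\quad\text{on }[t_1,T].
\]
Near $t_0$ the density and velocity are unchanged. On a very short interval there, we interpolate between $R$ and $R^\flat$ with a temporal cut-off. This multiplies the force by the cut-off and preserves all bounds, with $2\ve$ in place of $\ve$. We may thus assume that $R^\flat=R$ near $t_0$, and we extend the new triple by the old one to $[0,t_0]$.

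\emph{Step 2: removing the force.} We have $\cF(\rho^\flat,u^\flat)+\dv R^\flat=f$, with $\|f\|_X\le2\ve$. Let
\[
\mathbf g(t)=\frac{\int f\,dx}{\int\rho^\flat dx}=\frac{\partial_t\int\rho^\flat u^\flat dx}{\int\rho^\flat dx},
\]
which is smooth and vanishes on $[0,t_0]$. The field $f-\rho^\flat\mathbf g$ is mean-free. By Lemma \ref{Lem-N}, adding $\cN(f-\rho^\flat\mathbf g)\ge0$ to $R^\flat$ reduces the force to $\rho^\flat\mathbf g$, and changes $R^\flat$ by at most $C\ve$ in $X$.

The force $\rho^\flat\mathbf g$ is removed by a change of frame. Let $\ddot Y=\mathbf g$, with $Y=0$ on $[0,t_0]$. Then $|Y|+|\dot Y|\le C\ve$, and
\[
(\rho',u',R')(t,x)=(\rho^\flat,\,u^\flat-\dot Y,\,R^\flat)(t,x+Y(t))
\]
is a subsolution.

\emph{Step 3: the estimates.} Our norms are translation invariant, and $(\rho,u)$ is smooth on $J\times\T^d$. Hence $\mathrm d(\rho,u;\rho',u')\le C\ve$, and the left-hand side of \eqref{it4} is at most $C\ve$. By \eqref{adm}, $\rho'-\rho\le4\kappa+C\ve$, and for $d\ge3$ the same bound holds for $\rho-\rho'$.

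Let $v=\sqrt\rho u$ and $v'=\sqrt{\rho'}u'$. Then $|v'-v|\le C(|u'-u|+|\rho'-\rho|)$, and so
\[
\av{|v'-v|^2}=\av{|v'|^2-|v|^2}-2\av{(v'-v)\cdot v}\le\av{\tr R}+C\ve .
\]

If $d\ge3$, the two sides of the identity in \eqref{it5} differ by a continuous function of $t$. It vanishes on $[0,t_0]$, and it is bounded by $C\ve$ because $\Pi$ is Lipschitz on $[\kappa,L]$. We make the identity exact by adding $c(t)\Id$ to $R'$, with $|c|\le C\ve<\ve_0$. The stress remains positive definite. For small $\ve$, all of \eqref{it1}--\eqref{it5} follow. \qed

\subsection{Proof of Theorem \ref{Thm-main}}
Start from $(\rho_{(0)},u_{(0)},R_{(0)})=(\wt\rho,\wt u,\wt R)$. For $n\ge1$, obtain $(\rho_{(n)},u_{(n)},R_{(n)})$ from the previous triple by Theorem \ref{Thm-iter}, with
\[
t_0=2^{-n-1}T,\qquad t_1=2^{-n}T,\qquad\delta=\delta_n=4^{-n}\min\Big\{1,\ \ve_*,\ \min_{k<n}\min\rho_{(k)}\Big\}.
\]
By \eqref{it2}, $(\rho_{(n)},u_{(n)})$ converges in $C([0,T];L^1_x)$ to a pair $(\rho,u)$ with the required datum and with $\rho\le\wt\rho+\ve_*$. The gradients $\nabla u_{(n)}$ converge in $C_tL^p_x$ if $d\ge3$, and in $L^p_{t,x}$ if $d=2$. This gives (i) and the first two bounds in (iv).

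For every $t$ and $n$,
\[
|\{\rho(t)=0\}|\le\frac{\|\rho(t)-\rho_{(n)}(t)\|_{L^1}}{\min\rho_{(n)}}\le4^{-n},
\]
so $\rho(t)>0$ a.e. If $d\ge3$, then by \eqref{it5} the densities converge uniformly and $\rho\ge\frac23\min\wt\rho$. This proves (ii).

Let $v_k=\sqrt{\rho_{(k)}}u_{(k)}$. By \eqref{it1} and \eqref{it3},
\[
\av{|v_{k+1}-v_k|^2}\le\delta_k+\delta_{k+1}\quad\text{on }[2^{-k}T,T].
\]
Hence $v_k\to\sqrt\rho u$ on every interval $[s,T]$ with $s>0$, in $C_tL^2_x$ if $d\ge3$ and in $L^2_{t,x}$ if $d=2$. On the same intervals $R_{(k)}\to0$ in $L^1_{t,x}$. The pressures $P(\rho_{(k)})$ are uniformly bounded, by \eqref{hyp}, and converge in measure. Thus $(\rho,u)$ solves \eqref{CNS}.

For $d=2$, we sum \eqref{it4} at a time $t>0$ and let $t\to0$. This gives the last bound in (iv). For $d\ge3$, the identity in \eqref{it5} passes to the limit and gives the formula in (iii). In both cases $\rho|u|^2\in L^1_{t,x}$, so $(\rho,u)$ is a weak solution.

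Finally, for $d\ge3$ the function $\sqrt\rho u$ is bounded in $L^2_x$ and continuous in $L^1_x$, hence weakly continuous in $L^2_x$. If $\wt R(0)=0$, its norm is continuous at $t=0$, and strong continuity follows. \qed

\subsection{Proofs of Corollaries \ref{Cor-non} and \ref{Cor-energy}}
For Corollary \ref{Cor-non} we need subsolutions with the given datum and with $\wt R(0)=0$. The field
\[
F_0=\dv(\rho_0u_0\otimes u_0)+\nabla P(\rho_0)-\dv\bS(u_0)
\]
is continuous and mean-free. Let $F_s$ be its spatial mollification at scale $1/\log(2+1/s)$. Then $F_s\to F_0$ uniformly as $s\to0$, and $\|F_s\|_{C^k}$ is integrable in $s$ for every $k$. Let $m_0=\rho_0u_0$, and let $\gamma\in C^\infty([0,T];[0,1])$ equal $1$ near $t=0$. Put
\[
\wt m=\bar m_0+\gamma(t)\Big(m_0-\bar m_0-\int_0^tF_s\,ds\Big),\qquad\wt\rho=\rho_0-\int_0^t\dv\wt m\,ds,\qquad\wt u=\wt m/\wt\rho .
\]
If the support of $\gamma$ is short enough, then $\wt\rho>0$. The field $\cF(\wt\rho,\wt u)$ is continuous on $[0,T]\times\T^d$, is mean-free, and vanishes at $t=0$. By Lemma \ref{Lem-N}, for every integer $n\ge1$ the stress
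\[
\wt R_n=\cN\big(\cF(\wt\rho,\wt u)\big)+nt\,\Id
\]
completes $(\wt\rho,\wt u)$ to a subsolution with $\wt R_n(0)=0$. Apply Theorem \ref{Thm-main} with $\ve_*<T^2/2$. By (iii) or (iv), different values of $n$ give different solutions.

For Corollary \ref{Cor-energy}, take $\wt R=\frac2d(\cE_*-\cE[\wt\rho,\wt u])\Id$. For its last assertion, recall that the smooth solution satisfies
\[
\frac d{dt}\cE[\wt\rho,\wt u]=-\int\big(\mu|\nabla\wt u|^2+(\mu+\nu)(\dv\wt u)^2\big)dx .
\]
The right-hand side is nonpositive, and it is negative at $t=0$ if $\wt u(0)$ is not constant. So each of the non-increasing functions $\cE_*=(1-s)\cE[\wt\rho,\wt u]+s\,\cE[\wt\rho,\wt u](0)$, $0<s\le1$, is allowed. \qed

\subsection{Proof of Theorem \ref{Thm-vv}}
Choose $[s_0,s_1]\subset(0,T)$ with $I\subset(s_0,s_1]$. Let $(\cdot)_\ell$ denote space-time mollification with a nonnegative kernel, and put $u^\ell=(\rho u)_\ell/\rho_\ell$. On $[s_0,s_1]$ we have $\rho_\ell\to\rho$ uniformly and $u^\ell\to u$ in $C_tL^2_x$. Let $\bS_n$ be the viscous stress with coefficients $(\mu_n,\nu_n)$. Choose $\ell=\ell_n\to0$ so slowly that $\bS_n(u^\ell)\to0$ uniformly, and set
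\[
\wt R_n=\big[(\rho u\otimes u)_\ell-\rho_\ell u^\ell\otimes u^\ell\big]+\big(P(\rho)_\ell-P(\rho_\ell)\big)\Id+\bS_n(u^\ell)+c_n\Id .
\]
The square bracket is nonnegative by the Cauchy--Schwarz inequality, and it tends to zero in $C_tL^1_x$. The next two terms tend to zero uniformly. Hence we can choose $c_n\to0$ such that $(\rho_\ell,u^\ell,\wt R_n)$ is a subsolution on $[s_0,s_1]$, and $\wt R_n\to0$ in $C_tL^1_x$.

Theorem \ref{Thm-main}, with $\ve_*=1/n$, gives weak solutions such that $\rho_n\to\rho$ uniformly, $u_n\to u$ in $C_tL^1_x$, and $\cE[\rho_n,u_n]\to\cE[\rho,u]$ uniformly on $I$. Let $v_n=\sqrt{\rho_n}u_n$ and $v=\sqrt\rho u$. Then $\|v_n(t)\|_{L^2}\to\|v(t)\|_{L^2}$ uniformly on $I$. Since $\{v(t):t\in I\}$ is compact in $L^2$, also $\int(v_n-v)\cdot v\,dx\to0$ uniformly. Hence $v_n\to v$, and so $u_n\to u$, in $C(I;L^2_x)$. \qed

\appendix

\section{Tools for positive stresses}\label{App}

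The first lemma is a form of the decomposition of Nash \cite{N54}.

\begin{lemma}[Geometric lemma]\label{Lem-geo}
Let $R$ be continuous and positive definite on $J\times\T^d$, and let $\ve>0$. There are finitely many smooth functions $a_k\ge0$ and unit vectors $e_k\in\mathbb Q^d$ such that $0<R-\sum_ka_k\,e_k\otimes e_k\le\ve\,\Id$.
\end{lemma}

\begin{proof}
We may assume that $R>\ve\,\Id$. Using a partition of unity, approximate $R-\frac\ve2\Id$ by a combination of constant positive matrices with smooth nonnegative coefficients. Diagonalize these matrices, and approximate their eigenvectors by rational unit vectors, which are dense in the sphere. The total error can be made less than $\ve/4$ in operator norm.
\end{proof}

The kernel in the next lemma is modeled on the classical radial stress of a point load in elasticity. We denote the standard basis of $\R^d$ by $(\mathbf e_i)$.

\begin{lemma}[Positive inverse divergence]\label{Lem-N}
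For every continuous, spatially mean-free vector field $f(t,x)$ there is a continuous symmetric matrix field $\cN f\ge0$ such that
\[
f+\dv\cN f=0,\qquad\|\cN f(t)\|_{L^1}\le C_d\|f(t)\|_{L^1}\quad\text{for all } t .
\]
\end{lemma}

\begin{proof}
For a unit vector $v$, consider on $\R^d$ the matrix field
\[
K^0_v(x)=\frac d{|S^{d-1}|}\Big(1+\frac{v\cdot x}{|x|}\Big)\frac{x\otimes x}{|x|^{d+1}}\ge0 .
\]
It is locally integrable. By homogeneity, it is divergence-free away from the origin. Its flux through every sphere centered at the origin is $v$. So $\dv K_v^0=v\delta_0$.

Multiply $K_v^0$ by a nonnegative cut-off which equals $1$ near the origin and is supported in $B_{1/4}$, and regard the product as a field on $\T^d$. Its divergence is $v(\delta_0-1)+\Delta\omega$ for some smooth vector field $\omega$. Subtract $\nabla\omega+\nabla\omega^\top-(\dv\omega)\Id$, whose divergence is $\Delta\omega$, and add a large multiple of $\Id$. We obtain $K_v\in L^1(\T^d)$ with $K_v\ge0$ and $\dv K_v=v(\delta_0-1)$. Now set
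\[
\cN f=\sum_i\big(K_{-\mathbf e_i}*f_i^++K_{\mathbf e_i}*f_i^-\big),
\]
where $f_i^\pm\ge0$ are the positive and negative parts of the components of $f$.
\end{proof}

\begin{lemma}[Oscillatory forces]\label{Lem-osc}
Let $\Phi(t,\cdot)$, $t\in J$, be a smooth family of diffeomorphisms of $\T^d$. Let $\varphi$ be a smooth function and $F$ a smooth vector field. Let $G(t,\cdot)$ be mean-free and $\sigma^{-1}\Z^d$-periodic, with $G$ continuous and $\sigma\in\mathbb N$. Then the following hold, with $C$ independent of $G$ and $\sigma$.
\begin{enumerate}[(i)]
\item $|\int\varphi\,G(t,\Phi)\,dx|\le C\sigma^{-1}\|G(t)\|_{L^1}$.
\item There is a continuous $N\ge0$ such that $f=G(t,\Phi)F+\dv N$ is continuous and
\[
\|N(t)\|_{L^1}+\|f(t)\|_{L^1}\le C\sigma^{-1}\|G(t)\|_{L^1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), change variables to $y=\Phi(t,x)$. On each cube of side $\sigma^{-1}$, the function $G$ has zero mean and the smooth factor oscillates by at most $C\sigma^{-1}$.

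For (ii), write $G(t,y)=G_1(t,\sigma y)$ and put $N_i^\pm(t,y)=\sigma^{-1}\cN(\pm G_1\mathbf e_i)(t,\sigma y)$. Then $N_i^\pm\ge0$, $\dv N_i^\pm=\mp G\mathbf e_i$, and $\|N_i^\pm(t)\|_{L^1}\le C_d\sigma^{-1}\|G(t)\|_{L^1}$. Let $A=(\nabla\Phi)^{-1}$, and write $F=\sum_i(c_i^+-c_i^-)A\mathbf e_i$ with smooth $c_i^\pm\ge0$. Define
\[
N=\sum_{i,\pm}c_i^\pm\,A\,N_i^\pm(t,\Phi)\,A^\top\ge0 .
\]
By the chain rule, $\dv(cAM(\Phi)A^\top)$ equals $cA(\dv M)(\Phi)$ plus a linear expression in $M(\Phi)$ with smooth coefficients. By mollification, this remains true when $M$ and $\dv M$ are merely continuous. The leading terms of $\dv N$ add up to $-G(t,\Phi)F$. Hence $f$ is continuous and $|f|\le C\sum_{i,\pm}|N_i^\pm(t,\Phi)|$, which proves (ii).
\end{proof}

\end{document}
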